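\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\T{\mathbb T}
\newcommand\E{\mathbb E}
\renewcommand\P{\mathbb P}
\newcommand\1{\mathbf 1}
\newcommand\ii{\mathrm i}
\newcommand\eps{\varepsilon}
\newcommand\la{\lambda}
\newcommand\HS{\mathrm{HS}}
\newcommand\CA{\mathcal A}
\newcommand\CB{\mathcal B}
\newcommand\CC{\mathcal C}
\newcommand\CF{\mathcal F}
\newcommand\CG{\mathcal G}
\newcommand\CH{\mathcal H}
\newcommand\CN{\mathcal N}
\newcommand\CW{\mathcal W}
\newcommand\sE{\mathsf E}
\newcommand\ip[2]{\langle #1,#2\rangle}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\diag{diag}
\DeclareMathOperator\im{Im}
\DeclareMathOperator\re{Re}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

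\begin{document}
\title{Optimal Eigenvalue Repulsion for the Laplacian of Random Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\la_1\le\dots\le\la_n$ be the Laplacian eigenvalues of $G(n,p)$, with $p$ fixed. For each fixed $k$ we prove
$\P(\la_{i+k}-\la_i\le\delta n^{-1/2})\le C\delta^{k(k+3)/2}+Ce^{-cn}$
for all indices $i$ and all $\delta\ge0$. In particular, neighboring eigenvalues repel quadratically, the smallest gap is at least of order $1/n$, and a repeated eigenvalue is exponentially unlikely. The proof includes a no-structure delocalization theorem at exponentially small scales, which also covers the edges of the spectrum.
\end{abstract}
\maketitle

\section{Introduction}

Fix $0<p<1$ and let $A_n$ be the adjacency matrix of the Erd\H{o}s--R\'enyi graph $G(n,p)$. Tao and Vu \cite{TV} answered a question of Babai by showing that $A_n$ has simple spectrum with high probability, and Nguyen, Tao and Vu \cite{NTV} gave tail bounds for its eigenvalue gaps. For symmetric matrices with i.i.d.\ standardized subgaussian entries, Campos, Jenssen, Michelen and Sahasrabudhe \cite[Theorem 1.3]{CJMS2} proved
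\[
\P(\la_{i+k}-\la_i\le\delta n^{-1/2})\le(C\delta)^k+2e^{-cn}.
\]
For the Gaussian Orthogonal Ensemble (GOE) the exponent is $k(k+3)/2$ rather than $k$, because eigenvalues repel. See \cite{ESY} for repulsion estimates when the entries have a smooth density.

We consider the Laplacian $L_n=\diag(A_n\1)-A_n$. Its diagonal is determined by its other entries, and its rescaled limiting spectral distribution has unbounded support \cite{BDJ}. Huang and Landon \cite{HL} showed that its bulk gaps have asymptotically the GOE law, and the extreme eigenvalues are treated in \cite{CLO}. These limit theorems do not control very small gaps. The best bound we know of is due to Christoffersen, Luh, Nguyen and Wang.

\begin{theorem}[{\cite[Theorem 1.2]{CLNW}}]\label{thm:old}
For fixed $A$ and $\delta\ge n^{-A}$,
\[
\max_i\P\big(\la_{i+1}(L_n)-\la_i(L_n)\le\delta n^{-1/2}\big)=O(n^{o(1)}\delta).
\]
\end{theorem}

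It follows that the smallest gap is typically at least $n^{-3/2-o(1)}$. A bound of order $\delta^2$ is listed in \cite{CLNW} as an open problem, already for $A_n$. We prove it for $L_n$, without the factor $n^{o(1)}$ and down to exponentially small $\delta$.

\begin{theorem}[Eigenvalue repulsion for the Laplacian]\label{thm:main}
Fix $0<p<1$ and an integer $k\ge1$. There are $C,c>0$, depending only on $p$ and $k$, such that for all $\delta\ge0$,
\[
\max_{1\le i\le n-k}\P\big(\la_{i+k}(L_n)-\la_i(L_n)\le\delta n^{-1/2}\big)\le C\delta^{k(k+3)/2}+Ce^{-cn}.
\]
\end{theorem}

Both terms have the right form. The exponent is that of the GOE, so by the bulk universality in \cite{HL} it cannot be increased. Also, with probability at least $(1-p)^{(k+1)n}$ there are $k+1$ isolated vertices, and then $\la_1=\la_{k+1}$. The case $k=1$ and a union bound give the following.

\begin{corollary}\label{cor:min}
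For all $\delta\ge0$,
\[
\P\Big(\min_i\big(\la_{i+1}(L_n)-\la_i(L_n)\big)\le\delta/n\Big)\le C\delta^2+Ce^{-cn}.
\]
In particular, $L_n$ has a repeated eigenvalue with probability $e^{-\Theta(n)}$.
\end{corollary}

{\bf Notations.} We assume that $n$ is large. Positive constants $C,c$ may change from line to line and depend on $p$ and $k$, unless we say otherwise. Eigenvalues are listed in increasing order. We write $\|\cdot\|$ for the Euclidean and operator norms, and $\|x\|_\T$ for the distance from $x\in\R^m$ to $\pi\Z^m$. Subscripts such as $x_J$ and $W_{UT}$ denote subvectors and submatrices. A product of two vectors is taken coordinatewise.

\section{Additional Main Results and Our Approach}

\subsection{Switching and minors}
Put $W=A_n-\E A_n=(\omega_{jl})$, $d=W\1$ and $H=L_n-\E L_n=\diag(d)-W$. Then
\begin{equation}\label{eq:form}
\ip z{Hy}=\sum_{j<l}\omega_{jl}(z_j-z_l)(y_j-y_l),
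\end{equation}
and $L_n=H+pn$ on $\1^\perp$. For $U\subset[n]$, let $H^U$ be the centered Laplacian of the subgraph induced on $U$.

Let $w_r=(e_{2r-1}-e_{2r})/\sqrt2$. For $0\le r\le k$, let $M_r$ be the compression of $H$ to $\CH_r=\{\1,w_1,\dots,w_r\}^\perp$. Put $Z=[2k]$ and $\|y\|_*=\|y_{[n]\setminus Z}\|$. If $y\in\CH_r$, then $M_ry$ and $Hy$ agree outside $Z$.

We use the switching of \cite{CLNW}. Fix $1\le r\le k$, write $a=2r-1$ and $a'=2r$, and set
\[
I=\{j\ne a,a':\omega_{ja}\ne\omega_{ja'}\},\qquad \xi_j=\omega_{ja}-\omega_{ja'}\quad(j\in I).
\]
Let $\CF_r$ be generated by $\omega_{aa'}$, the sums $\omega_{ja}+\omega_{ja'}$ for $j\ne a,a'$, and the edges avoiding $\{a,a'\}$. Given $\CF_r$, the $\xi_j$ are independent uniform signs. The set $I$, the operator $M_r$ and the numbers
\[
h_s=\ip{w_s}{Hw_s}=\tfrac12(d_{2s-1}+d_{2s})+\omega_{2s-1,2s}\qquad(s\le r)
\]
are $\CF_r$-measurable. Define $\partial:\CH_r\to\R^I$ by $(\partial y)_j=(y_a-y_j)/\sqrt2$, and write $x_\sigma=\partial^*\sigma$. Outside $Z$, the vector $x_\sigma$ equals $-\sigma/\sqrt2$, where $\sigma$ is extended by zero. By \eqref{eq:form},
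\begin{equation}\label{eq:block}
M_{r-1}=\begin{pmatrix}h_r&x_\xi^T\\x_\xi&M_r\end{pmatrix}\qquad\text{on }\R w_r\oplus\CH_r.
\end{equation}
With $\beta=p(1-p)/2$, we have $3\beta n\le|I|\le0.6n$ with probability $1-e^{-cn}$. Call $\sigma\in\{0,\pm1\}^n$ \emph{admissible} if it is supported in $I$ and has at least $\beta n$ nonzero entries.

\subsection{No-structure delocalization}
Our first ingredient says that approximate solutions of the eigenvalue equation stay away from the lattice on every large set of coordinates.

\begin{theorem}\label{thm:struct}
There is $c_1>0$ such that, for each $r\in[k]$, the following holds with probability at least $1-Ce^{-cn}$. Let $1\le E\le c_1\sqrt n$, $\kappa=c_1E^{-3}$, $|\mu|\le E\sqrt n$ and $\theta\in\R$, and let $\sigma$ be admissible. Suppose that $y\perp\1$, $y_a=y_{a'}$, $\|y\|\le e^{c_1n}$ and
\[
\|(H-\mu)y-\theta\sigma\|_*\le\kappa\sqrt n\min(\|y\|,\sqrt n).
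\]
Then, for all $J\subset[n]$ with $|J|\ge\beta n$ and all $\phi\in\R$,
\[
\|y_J-\phi\1\|_\T\ge\min(\kappa\|y\|,c_1\sqrt n).
\]
\end{theorem}

This combines no-gaps delocalization \cite{RV3} with an exponential lower bound on the least common denominator \cite{RV1}. Affine statements of this kind, at polynomial scales, are in \cite{CLNW}. Our proof adapts ideas of \cite{CJMS1}: comparison with a lazy matrix, averaging over the vector (going back to \cite{Ti}), and negative correlation between small ball and rank events. Random perturbation replaces nets, in the spirit of \cite{Li}. The additional difficulties are the dependent diagonal and the large values of $E$, where eigenvectors can be localized.

\subsection{A conditional repulsion estimate}

\begin{theorem}\label{thm:cond}
For each $r\in[k]$ there is $\CG_r\in\CF_r$, of probability at least $1-Ce^{-cn}$, on which the following holds. Let $l\in[k]$, $1\le E\le c_1\sqrt n$, $\Gamma\ge1$ and $e^{-c_1n/3}\le\eps\le1$. Let $\CC$ be the event that
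\begin{itemize}
\item $\la_i(M_{r-1}),\dots,\la_{i+l}(M_{r-1})$ lie in $[-E\sqrt n,E\sqrt n]$ and within $\eps$ of each other, and
\item the projection $P$ onto the span of some corresponding orthonormal eigenvectors satisfies $1/\Gamma\le\|Pw_r\|\le2/\Gamma$.
\end{itemize}
Then $\P(\CC\mid\CF_r)\le CE^C(\eps\Gamma)^{l+1}+Ce^{-cn}$.
\end{theorem}

The method of \cite{NTV,CLNW} uses that a cluster makes a linear form in $\xi$ small. A cluster also confines a quadratic form to a short interval, and this supplies one more power of $\eps$. We estimate the joint event by symmetrization, as in \cite{Go,CJMS2}, arranged so that the linear terms survive. We also keep a lower bound on the gradient of the quadratic form, an idea suggested by the Gaussian surface area bound of \cite{Ka}. As a result, no local law is needed.

\subsection{Large coordinates of eigenvectors}
To remove the factor $E^C$, we average over pairs $a,a'$ with weight $\|Pw\|^2$. An eigenvector at energy $E\sqrt n$ lives mostly on vertices whose degree deviates by about $E\sqrt n$, and such degrees have Gaussian tails. When $k=1$, all dyadic values of $\Gamma$ contribute equally to the resulting bound. The next result limits their number.

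\begin{theorem}\label{thm:deloc}
There is $C_1\ge10$ such that, for $1\le E\le(\log n)^{1/4}$ and $\eta=e^{-C_1E^2}$, the following holds with probability at least $1-e^{-\sqrt n}$. If $\|y\|\le1$, $|\mu|\le E\sqrt n$ and $\|(H-\mu)y\|_*\le\eta\sqrt n$, then $\|y_T\|\le1/20$ whenever $|T|\le\eta^8n$.
\end{theorem}

\subsection{Further remarks}
The scale $1/n$ in Corollary \ref{cor:min} is the one predicted by the GOE. We do not prove a matching upper bound or a limit law for the smallest gap, and we do not find the best constant $c$ in the exponential term.

\section{Supporting Lemmas}

We use three standard facts.

First, a net argument and Hoeffding's inequality \cite[Section 4.4]{Ve} give $\|W\|\le C_0\sqrt n$ with probability at least $1-e^{-n}$. We call this the \emph{norm event}. On it, $\|d\|\le C_0n$. The same argument shows, for $1/n\le\nu\le1/2$, that with probability at least $1-e^{-\nu n}$ all submatrices of $W$ with at most $\nu n$ rows and columns have norm at most $C\sqrt{\nu n\log(1/\nu)}$.

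Second, let $X$ have i.i.d.\ centered subgaussian coordinates and let $R$ be a fixed real or complex matrix. The Hanson--Wright inequality \cite{RV2} gives
\begin{equation}\label{eq:HW}
\P(\|RX\|\le c\|R\|_\HS)\le2\exp(-c\|R\|_\HS^2/\|R\|^2),
\end{equation}
where $c$ depends only on the variance and the subgaussian norm.

Third, by Vaaler's theorem \cite{Va}, the intersection of $[-\frac12,\frac12]^m$ with any linear subspace has volume at least $1$ in that subspace.

\medskip
Both $|\cos t|$ and $|\E e^{\ii\omega_{12}t}|$ are at most $e^{-c\|t\|_\T^2}$. A \emph{lazy} variable $b$ equals each of $\pm2$ with a small probability $\nu/2$ and is zero otherwise, so that $\E e^{\ii bt}=1-2\nu\sin^2t$. Given $c_0>0$, we can choose $\nu$ and $c$ so that
\begin{equation}\label{eq:lazy}
e^{-c_0\|t\|_\T^2}\le\E e^{\ii bt}\le e^{-c\|t\|_\T^2}\qquad(t\in\R).
\end{equation}

If $v\in\R^m$ has $1/2\le|v_j|\le K$ for all $j$, then H\"older's inequality, used as in \cite{Ha}, gives
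\begin{equation}\label{eq:halasz}
\int_s^{s+1}e^{-c_0\|\theta v+u\|_\T^2}d\theta
\le\prod_{j=1}^m\Big(\int_s^{s+1}e^{-c_0m\|\theta v_j+u_j\|_\T^2}d\theta\Big)^{1/m}\le\frac{C(c_0,K)}{\sqrt m}
\end{equation}
for all $s$ and $u$. The next lemma is a Fourier form of the negative correlation inequality of \cite{CJMS1}.

\begin{lemma}\label{lem:neg}
Let $\Omega$ be a $D\times l$ matrix with $l$ singular values in $[1/2,2]$, and let $g$ be standard Gaussian in $\R^l$. For each $c_0>0$ there are $C,c>0$, depending only on $c_0$, such that
\[
\E e^{-c_0\|u+\Omega g\|_\T^2}\le Ce^{-cl-c\|u\|_\T^2}\qquad(u\in\R^D).
\]
\end{lemma}
\begin{proof}
We may assume $c_0\le1/16$. Let $b$ have independent lazy coordinates. By \eqref{eq:lazy} and \eqref{eq:HW}, the left side is at most $\E e^{-\|\Omega^Tb\|^2/2}\le Ce^{-cl}$. Since $\|u+\Omega g\|_\T^2\ge\|u\|_\T^2/2-4\|g\|^2$, it is also at most $2^{l/2}e^{-c_0\|u\|_\T^2/2}$. Take a geometric mean of the two bounds, with a small weight on the second.
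\end{proof}

\section{No-Structure Delocalization: Proof of Theorem \ref{thm:struct}}

We choose constants in the order $\beta_0,\beta_1,K,\alpha,c_1$, with $K$ large and the others small in terms of their predecessors. In this section $C,c$ may also depend on $\beta_0,\beta_1,K$, but never on $\alpha$ or $c_1$. After decreasing $c_1$, it suffices to treat $y\ne0$ and $E=\lceil\max(1,|\mu|/\sqrt n)\rceil$.

\subsection{Decomposition of vectors}

\begin{lemma}\label{lem:sparse}
There is $c_2=c_2(p)>0$ such that the following holds with probability $1-Ce^{-cn}$. If $x_a=x_{a'}$ and $x$ has at most $c_2n$ nonzero entries, then for each $\phi\in\R$ at least $c_2n$ indices $j\notin I\cup Z$ satisfy $|(Wx)_j-\phi|\ge c_2\|x\|$.
\end{lemma}
\begin{proof}
Condition on $I$, with $|I|\le0.6n$, and fix such a unit vector $x$. At least $n/3$ rows lie outside $I\cup Z\cup\operatorname{supp}x$. In these rows $\omega_{ja}=\omega_{ja'}$ is still a nondegenerate random variable. Group the rows into pairs $j,j'$. The differences $(Wx)_j-(Wx)_{j'}$ are independent and symmetric, with variance bounded below and bounded fourth moment. By the Paley--Zygmund and Chernoff inequalities, at least $c'n$ of them exceed $c'$ in absolute value, with probability $1-e^{-c'n}$. Here $c'=c'(p)$.

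On the norm event, moving $x$ by a sufficiently small constant leaves half of these differences above $c'/2$. For small $c_2$, the vectors under consideration have a net of that precision and of size at most $e^{c'n/2}$. Take a union bound. In each surviving pair, one row is at distance at least $c'/4$ from $\phi$.
\end{proof}

From now on, assume the norm event, the event of Lemma \ref{lem:sparse}, and $|I|\le0.6n$. Let $y$ satisfy the hypotheses of Theorem \ref{thm:struct}. Let $\bar y$ be a median of its coordinates, put $y'=y-\bar y\1$, and let $s$ be the $\lceil\beta_0n\rceil$-th largest of the $|y'_j|$.

\begin{lemma}\label{lem:flat}
We have $\|y\|\le\|y'\|\le KE\sqrt n\,s$. Moreover, $|y'_j|\le Ks$ for all but $\beta_1n$ indices.
\end{lemma}
\begin{proof}
Since $y\perp\1$, we have $\|y\|\le\|y'\|$. Scale so that $\|y'\|=1$. For some $\rho$ with $\|\rho\|\le c_1\sqrt n$,
\begin{equation}\label{eq:row}
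(d_j-\mu)y'_j=(Wy')_j+\mu\bar y+\theta\sigma_j+\rho_j\qquad(j\notin Z).
\end{equation}
The first claim is clear unless $s\sqrt n$ is less than a small constant. In that case let $x$ be the restriction of $y'$ to the coordinates with $|y'_j|>s$. Then $\|y'-x\|\le s\sqrt n$ and $\|x\|\ge1/2$. Lemma \ref{lem:sparse} gives $c_2n$ rows with $\sigma_j=0$ and $|(Wx)_j+\mu\bar y|\ge c_2/2$. Each of the conditions
\[
|(W(y'-x))_j+\rho_j|>c_2/4,\qquad |d_j|>C\sqrt n,\qquad |y'_j|>s
\]
holds in at most $c_2n/4$ rows. In a remaining row, \eqref{eq:row} gives $CE\sqrt n\,s\ge c_2/4$. This proves the first claim.

At most $\beta_1n$ coordinates of $y'$ exceed $(\beta_1n)^{-1/2}$ in absolute value, so the second claim follows when $E$ is bounded. Suppose that $E$ is large in terms of $\beta_1$, so that $|\mu|\ge E\sqrt n/2$. All but $\beta n/2$ rows satisfy $|y'_j|\le s$, $|d_j|\le C\sqrt n$ and $|(Wy')_j|+|\rho_j|\le C$. Apply \eqref{eq:row} to one such row with $\sigma_j=0$ and one with $\sigma_j\ne0$. This gives
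\[
|\mu\bar y|+|\theta|\le C(E\sqrt n\,s+1)\le CE\sqrt n\,s.
\]
All but $\beta_1n$ rows lie outside $Z$ and satisfy $|d_j|\le|\mu|/2$ and $|(Wy')_j|+|\rho_j|\le C/\sqrt{\beta_1}$. For these rows, \eqref{eq:row} gives $|y'_j|\le Ks$.
\end{proof}

\subsection{An averaged small ball estimate}
Put $m=\lfloor\beta_0n/4\rfloor$ and $\varphi(\theta)=\sqrt{\alpha n}\min(|\theta|/E,1)$. For disjoint $m$-element sets $S_+,S_-$, match their elements in increasing order, and let $\Delta_Sx\in\R^m$ list the differences of $x$ across this matching.

Let $U\subset[n]$ contain $S=S_+\cup S_-$, with $N=|U|\ge n/2$, and put $R=U\setminus S$. For $t>0$ put $\varsigma=t\sqrt n$ and
\[
\Psi(x)=\E_z\prod_{j<l\in U}\big|\E e^{\ii\omega_{jl}(z_j-z_l)(x_j-x_l)}\big|,
\]
where $z$ has independent $N(0,\varsigma^{-2})$ coordinates. By \eqref{eq:form} and Markov's inequality, for every $f\in\R^U$,
\begin{equation}\label{eq:Psi}
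\P(\|H^Ux+f\|\le Ctn)\le e^{C^2n/2}\,\E e^{-\|H^Ux+f\|^2/2\varsigma^2}\le e^{C^2n/2}\Psi(x).
\end{equation}

\begin{prop}\label{prop:avg}
Let $E\le\sqrt{\alpha n}$, $e^{-c\alpha n}\le t\le1/E$ and $\tau=1/(3E)$. Suppose that $x\in\R^U$ satisfies
\begin{gather}
1/2\le x_j-x_l\le3K\qquad(j\in S_+,\ l\in S_-),\label{eq:S1}\\
\|\theta\Delta_Sx\|_\T+C\varsigma|\theta|\ge\varphi(\theta)\qquad(\theta\in\R).\label{eq:S2}
\end{gather}
Let $g$ be standard Gaussian on a subspace $V\subset\R^R$ of codimension at most $3m$. Then $\E_g\Psi(x+\tau g)\le C^nt^N$.
\end{prop}
\begin{proof}
\emph{Step 1: lazy matrices.} List $S$ by alternating between $S_+$ and $S_-$, each in increasing order. Put $D=2m-1$, and let $\nabla:\R^S\to\R^D$ take successive differences. Then $\|\nabla\|\le2$, $\|\nabla u\|_\T\le2\|u\|_\T$ and $\det\nabla\nabla^T=2m$. For $j\in R$,
\[
\nabla\big((z_l-z_j)(x_l-x_j)\big)_{l\in S}=\nabla(zx)-z_j\nabla x-x_j\nabla z.
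\]
Let $B$ be a $D\times R$ matrix of independent lazy entries, with columns $b_j$. Let $Y$ be the Laplacian on $S$ with independent lazy edge weights. Discard the edges inside $R$. By \eqref{eq:lazy}, the product defining $\Psi(x)$ is at most
\[
\E_{B,Y}\exp\Big(\ii\ip{z_S}{Yx_S}+\ii\sum_{j\in R}\ip{b_j}{\nabla(zx)-z_j\nabla x-x_j\nabla z}\Big).
\]
Replace $x$ by $x+\tau g$, and integrate over $z_R$, $g$ and $z_S$. Let $\Pi$ be the projection onto $V$, and put $\Theta=\varsigma^2+\tau^2\nabla^TB\Pi B^T\nabla$. We obtain
\begin{equation}\label{eq:three}
\E_g\Psi(x+\tau g)\le\E_B\Big[e^{-\|B^T\nabla x\|^2/2\varsigma^2}\cdot\frac{\varsigma^{2m}}{\sqrt{\det\Theta}}\cdot\E_Ye^{-\ip u{\Theta^{-1}u}/2}\Big],
\end{equation}
where $u=Yx_S+u_0$ and $u_0$ does not depend on $Y$.

\emph{Step 2: the last two factors.} The last factor increases if we replace $\Theta$ by $\Theta'=\Theta+\tau^2n$. Since $\|B\|_\HS^2\le4Dn$, we have $\tr\Theta'\le C\tau^2mn$, and hence $\det\Theta'\le(C\tau^2n)^{2m}$. By Fourier inversion and \eqref{eq:lazy}, this factor is at most
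\[
(C\tau\sqrt n)^{2m}\int_{\R^S}\exp\Big(-\frac{\tau^2n\|z\|^2}2-c\sum_{j\in S_+,\,l\in S_-}\|(z_j-z_l)(x_j-x_l)\|_\T^2\Big)dz.
\]
Integrate the coordinates in the listed order, using for each one the edges to later vertices. Since $\tau^2n\ge1$, \eqref{eq:halasz} and \eqref{eq:S1} bound the $j$-th integral by $C(2m-j+1)^{-1/2}$. So the last factor is at most $C^n\tau^{2m}$.

Let $\eta>0$ be a small constant depending only on $p$. Let $\ell(B)$ count the singular values of $\Pi B^T$, among all $D$ of them, that are at most $\eta\sqrt n$. Since $\nabla\nabla^T\preceq4$ and $\det\nabla\nabla^T\ge1$, the middle factor is at most
\[
\det\big(\tfrac14+\tau^2\varsigma^{-2}B\Pi B^T\big)^{-1/2}\le2^D\big(t/(\tau\eta)\big)^{D-\ell(B)}.
\]
Thus the last two factors together are at most $C^nt^{D-\ell(B)}$. We claim that, for some $c'=c'(p)>0$ and all $0\le l\le D$,
\begin{equation}\label{eq:rank}
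\E_B\big[e^{-\|B^T\nabla x\|^2/2\varsigma^2}\1_{\ell(B)\ge l}\big]\le C^nt^{|R|}e^{-c'ln}.
\end{equation}
We may assume $t\ge e^{-c'n}$, so \eqref{eq:three} is then at most $C^nt^{|R|+D}=C^nt^{N-1}$. This suffices, because $1/t\le e^n$.

\emph{Step 3: proof of \eqref{eq:rank}.} By \eqref{eq:S2}, $\|\theta\nabla x\|_\T^2+\varsigma^2\theta^2\ge c\varphi(\theta)^2$. Apply \eqref{eq:halasz} on unit intervals. For $\theta\sim N(0,\varsigma^{-2})$ and any fixed $c_0>0$, this gives
\begin{equation}\label{eq:onerow}
\E e^{-c_0\|\theta\nabla x\|_\T^2}\le\frac{C\varsigma}{\sqrt n}\sum_{j\ge0}e^{-c\varphi(j)^2-\varsigma^2j^2/4}\le Ct\big(1+e^{-c\alpha n}/\varsigma\big)\le Ct.
\end{equation}
Here we used $E^2\le\alpha n$ and the lower bound on $t$. Together with \eqref{eq:lazy}, this proves the case $l=0$.

Let $l\ge1$ and $\ell(B)\ge l$. There is a $D\times l$ matrix $\Omega_0$ with orthonormal columns and $\|\Pi B^T\Omega_0\|_\HS\le\eta\sqrt{ln}$. Let $\Omega$ be a $D\times l$ matrix of independent $N(0,1/D)$ entries, and let $\mathcal O$ be the set of matrices with singular values in $[1/2,2]$. We have $\E\|\Omega\|\le2$ and $\E\|\Pi B^T\Omega\|_\HS^2\le4ln$. So, with probability at least $1/2$, the matrix $\Omega'=\Omega_0+\eta\Omega$ lies in $\mathcal O$ and satisfies $\|\Pi B^T\Omega'\|_\HS\le5\eta\sqrt{ln}$. On $\mathcal O$, the density of $\Omega'$ is at most $(e^2/\eta)^{Dl}$ times that of $\Omega$. Hence
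\begin{equation}\label{eq:frame}
\1_{\ell(B)\ge l}\le2(e^2/\eta)^{Dl}e^{13\eta^2ln}\,\E_\Omega\big[\1_{\Omega\in\mathcal O}\,e^{-\|\Pi B^T\Omega\|_\HS^2/2}\big].
\end{equation}

Fix $\Omega\in\mathcal O$. Let $\theta_j$ be independent $N(0,\varsigma^{-2})$ variables. Let $g_j$ be the columns of an $l\times R$ matrix whose rows are independent standard Gaussians on $V$. By \eqref{eq:lazy},
\[
\E_Be^{-\|B^T\nabla x\|^2/2\varsigma^2-\|\Pi B^T\Omega\|_\HS^2/2}\le\E\exp\Big(-c_0\sum_{j\in R}\|\theta_j\nabla x+\Omega g_j\|_\T^2\Big),
\]
where $c_0=c_0(p)\le1$. Add an independent matrix whose rows are standard Gaussians on $V^\perp$. This makes the columns independent. With probability at least $1/2$, the added matrix has squared Hilbert--Schmidt norm at most $6ml$. Since $\|u\|_\T^2\ge\|u+v\|_\T^2/2-\|v\|^2$, the last display is at most
\[
2e^{24ml}\Big(\E e^{-\frac{c_0}2\|\theta\nabla x+\Omega\gamma\|_\T^2}\Big)^{|R|}\le2e^{24ml}\big(Cte^{-c''l}\big)^{|R|}.
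\]
Here $\gamma$ is standard Gaussian in $\R^l$, we used Lemma \ref{lem:neg} and \eqref{eq:onerow}, and $c''$ depends only on $p$. Now combine this with \eqref{eq:frame}. As $|R|\ge n/3$, choosing first $\eta$ and then $\beta_0$ small proves \eqref{eq:rank}.
\end{proof}

\subsection{Completing the proof}
Suppose that $y$ violates the conclusion of Theorem \ref{thm:struct}.

\emph{Step 1: choice of scale.} Put $x=y'/s$. Let $T$ consist of $Z$ and the exceptional indices of Lemma \ref{lem:flat}, and put $U=[n]\setminus T$ and $N=|U|$. Then $|T|\le2\beta_1n$ and $\|x_U\|_\infty\le K$. By the definitions of $s$ and $\bar y$, there are $m$-element sets $S_\pm\subset U$ with $x_j-x_l\ge1$ for all $j\in S_+$ and $l\in S_-$.

Call $\Lambda>0$ \emph{resonant} if $\|\Lambda\Delta_Jx\|_\T<\varphi(\Lambda)$ for some disjoint $m$-element sets $J_\pm\subset U$. The failure of the conclusion and the bound $\|y\|\le KE\sqrt n\,s$ show that $s$ is resonant, when $c_1$ is small. For $\Lambda\le\Lambda_0:=1/(4K)$, both sides of the defining inequality are linear in $\Lambda$. So there is a resonant $\Lambda\in[\Lambda_0,\max(s,\Lambda_0)]$ such that no number in $[\Lambda_0,\Lambda/2]$ is resonant. Fix corresponding sets $J_\pm$, and put
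\[
t=\sqrt\alpha/\max(E,\Lambda),\qquad\text{so that}\qquad\varphi(\Lambda)=\Lambda t\sqrt n.
\]
Since $s\le2e^{c_1n}$, the conditions on $E$ and $t$ in Proposition \ref{prop:avg} hold for small $c_1$.

The vector $x$ satisfies \eqref{eq:S2}. For $|\theta|\le\Lambda_0$ this follows from $\|\theta\Delta_Sx\|_\T\ge|\theta|\sqrt m$. For $\Lambda_0\le|\theta|\le\Lambda/2$ it follows from the choice of $\Lambda$. For $|\theta|\ge\Lambda/2$ it follows from $2\varsigma|\theta|\ge\varphi(\theta)$. The hypothesis on $y$ also gives real numbers $\theta',\phi'$ with
\begin{equation}\label{eq:res}
\|(H-\mu)x-\theta'\sigma-\phi'\1\|_*\le c_1KnE^{-3}\min(E,1/s)\le tn/E.
\end{equation}
Round $\mu$ toward zero to a multiple of $e^{-n}$, and round $\Lambda$ to a multiple of $1/n$. This affects \eqref{eq:S2}, \eqref{eq:res} and the resonance inequality only by constant factors. There are now at most $C^n$ choices of the data $(E,\mu,\Lambda,\sigma,T,S_\pm,J_\pm)$. We fix one.

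\emph{Step 2: a space of candidates.} Condition on the edges meeting $T$. Write $H=H^U+H^0$, so that $H^0$ is fixed, and put $\tilde d=W_{UT}\1$. By the norm event and Lemma \ref{lem:sparse}, we need only consider exposed edges for which
\[
\|\tilde d\|\le C_0\sqrt{n|T|},\qquad\|W_{U,T\setminus Z}\,v\|_1\ge cn\|v\|\quad(v\in\R^{T\setminus Z}).
\]
By duality, each $v\in\R^{T\setminus Z}$ equals $W_{T\setminus Z,U}\,z$ for some $z$ with $\|z\|_\infty\le C\|v\|/n$.

Let $\CW\subset\R^U\times\R^U$ be the space of all pairs $(v_U,f_U/\sqrt n)$, where $(v,\theta,\phi)$ ranges over the elements of $\R^{n+2}$ for which
\[
f=(H^0-\mu)v-\theta\sigma-\phi\1\quad\text{vanishes on }T\setminus Z.
\]
These equations are independent, so $\dim\CW\le N+2k+2$.

By \eqref{eq:res}, we obtain a point of $\CW$ from $x$ by adding a vector supported in $U$, of supremum norm at most $Ct/E$. This changes $f_U$ by at most $Ctn$. Add to this point any element of $\CW\cap[-t,t]^{2N}$. On the norm event, $\|H^Uz\|\le Cn\|z\|_\infty$ for all $z$. So all the resulting points $(v,f)$ satisfy
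\[
\|v-x_U\|_\infty\le Ct,\qquad\|(v,f)\|\le C\sqrt n,\qquad\|H^Uv+\sqrt n\,f\|\le Ctn.
\]
By Vaaler's theorem, they have standard Gaussian measure at least $c^nt^{N+2k+2}$ in $\CW$. For small $\alpha$, each such $v$ lies in the set $\Sigma$ of vectors satisfying \eqref{eq:S1}, \eqref{eq:S2} and
\begin{equation}\label{eq:S3}
\|\Lambda\Delta_Jv\|_\T\le C\varphi(\Lambda).
\end{equation}
By Markov's inequality and \eqref{eq:Psi}, the conditional probability of a violation with these data is at most
\begin{equation}\label{eq:first}
C^nt^{-N-2k-2}\,\E[\1_\Sigma(v)\Psi(v)],
\end{equation}
where $(v,f)$ is standard Gaussian on $\CW$.

\emph{Step 3: the gain.} Let $V^*$ consist of the $g\in\R^U$ that satisfy $W_{TU}g=0$ and vanish wherever $|\tilde d_j|>\sqrt n$. Its codimension is at most $(C_0^2+1)|T|\le m/2$. For $g\in V^*$, the point $(g,(\tilde d-\mu)g/\sqrt n)$ lies in $\CW$ and has norm at most $\|g\|/\tau$. Comparing covariances, we may therefore write
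\[
v=v_0+\tau g_1+\tau g_2
\]
with independent summands, where $g_1$ and $g_2$ are standard Gaussians on
\[
V_1=V^*\cap\R^{J_+\cup J_-},\qquad V_2=V^*\cap\R^{R\setminus(J_+\cup J_-)}.
\]
Membership in $\Sigma$ does not depend on $g_2$. By Proposition \ref{prop:avg}, the expectation in \eqref{eq:first} is at most $C^nt^N$ times the probability of \eqref{eq:S3}.

Put $\la=\min(\Lambda\tau,1)$, so that $\varphi(\Lambda)\le3\la\sqrt{\alpha n}$. Write $\Lambda\tau g_1$ as $\la g$ plus an independent vector, where $g$ is standard Gaussian on $V_1$. Let $g'$ be an independent standard Gaussian on the orthogonal complement of $V_1$ in $\R^{J_+\cup J_-}$. Then $\|g'\|\le\sqrt{\alpha n}$ with probability at least $(c\sqrt\alpha)^{m/2}$. The coordinates of $\la\Delta_J(g+g')$ are independent, and modulo $\pi$ they have density at most $C/\la$. Thus, for any $u$,
\[
\P\big(\|u+\la\Delta_J(g+g')\|_\T\le C\la\sqrt{\alpha n}\big)\le C^n\,\E e^{-\|u+\la\Delta_J(g+g')\|_\T^2/(\la^2\alpha)}\le C^n\alpha^{m/2}.
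\]
Hence \eqref{eq:S3} has probability at most $C^n\alpha^{m/4}$.

For small $c_1$ we have $t^{-2k-2}\le e^n$. The sum of \eqref{eq:first} over all data is then at most $C^n\alpha^{m/4}$, which is at most $e^{-n}$ for small $\alpha$. \qed

\section{Conditional Repulsion: Proof of Theorem \ref{thm:cond}}

Let $\CG_r$ be the event that $|I|\ge3\beta n$ and that, for some choice of the signs $\xi$, both the norm event and the conclusion of Theorem \ref{thm:struct} hold. Condition on $\CF_r$ and assume $\CG_r$. Write $M=M_r$, $w=w_r$, $x=x_\xi$ and $\mu=\la_i(M)$. If $\CC$ is possible, then by interlacing $|\mu|\le E\sqrt n$, and $M$ has at least $l$ eigenvalues within $\eps$ of $\mu$.

Let $\zeta$ be a vector of uniform signs on a set $J\subset I$ with $|J|\ge\beta n$. Suppose that $y\in\CH_r$, $\|y\|\le e^{c_1n}$, $\sigma$ is admissible, and $\rho=\|(M-\mu)y-\theta x_\sigma\|\le\kappa n$. Then
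\begin{equation}\label{eq:char}
\big|\E e^{\ii\ip{x_\zeta}y}\big|=\prod_{j\in J}|\cos(\partial y)_j|\le e^{-c\kappa^2\|y\|^2+c\rho^2/n}+e^{-cn}.
\end{equation}
Indeed, this is trivial if $\rho>\kappa\sqrt n\|y\|$. Otherwise it follows from Theorem \ref{thm:struct} applied to $y/\sqrt2$.

\subsection{Linear and quadratic constraints}
Assume $\CC$. For a unit eigenvector $v_j$ of $M$ with eigenvalue $\mu_j$, \eqref{eq:block} gives $(M_{r-1}-\mu_j)v_j=\ip x{v_j}w$. Applying $P$, we get, for an orthonormal eigenbasis,
\begin{equation}\label{eq:lin}
|\ip x{v_j}|\le\Gamma(|\mu_j-\mu|+\eps)\|Pv_j\|,\qquad\sum_j\|Pv_j\|^2\le l+1.
\end{equation}
We distinguish two $\CF_r$-measurable cases.

{\bf Case 1.} At least $l+1$ eigenvalues of $M$ lie within $10\eps$ of $\mu$. Let $\CN$ be the span of $l+1$ corresponding eigenvectors, and put $G=0$.

{\bf Case 2.} Exactly $l$ eigenvalues do. Let $\CN$ be the span of their eigenvectors. Let $G$ equal $(M-\mu)^{-1}$ on $\CH_r\ominus\CN$, and zero on $\CN$ and on $w$. Then $\|G\|\le1/(10\eps)$.

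In both cases, \eqref{eq:lin} gives
\begin{equation}\label{eq:upper}
\|P_\CN x\|\le C\eps\Gamma,\qquad\|Gx\|\le C\Gamma.
\end{equation}

In Case 2, choose a unit vector $u\perp\CN$ in the range of $P$. Put $b=\ip uw$ and $u'=(M_{r-1}-\mu)u$, so that $|b|\le2/\Gamma$ and $\|u'\|\le\eps$. By \eqref{eq:block}, $u-b(w-Gx)=Gu'$, which has norm at most $1/10$. Hence $|b|\,\|w-Gx\|\ge9/10$. It follows that $\|w-Gx\|\ge0.45\,\Gamma$ and, by \eqref{eq:upper}, that $|b|\ge c/\Gamma$. Moreover,
\[
(M_{r-1}-\mu)(w-Gx)=(h_r-\mu-\ip x{Gx})w+P_\CN x.
\]
Taking the inner product with $u$, we conclude that
\begin{equation}\label{eq:quad}
|h_r-\mu-\ip x{Gx}|\le C\eps\Gamma^2,\qquad\text{and}\qquad\|Gx\|\ge\Gamma/3\ \text{ if }\Gamma\ge10.
\end{equation}

Replace $\Gamma$ by $\max(\Gamma,\kappa^{-2})$. This costs a factor $CE^C$ and preserves all the upper bounds above. We use the lower bound on $\|Gx\|$ only when $\Gamma>\kappa^{-2}$. Put $t=\eps\Gamma$. We may assume $t\le c\kappa^2$, since otherwise the theorem is trivial.

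\subsection{A weighted characteristic function}
Define
\[
\chi(v)=\exp\Big(-\frac{\|P_\CN v\|^2}{4t^2}-\frac{\|Gv\|^2}{4\Gamma^2}\Big),\qquad
\Lambda=1+\frac{\|G\|_\HS}\Gamma,\qquad
\CA=\frac{C(t/\kappa)^{\dim\CN}}{\kappa\Lambda}\le1.
\]
For $\zeta$ as above, put $Y_J(y)=|\E\chi(x_\zeta)^2e^{\ii\ip{x_\zeta}y}|$. Clearly $Y_J(y)\le Y_J(0)$.

\begin{lemma}\label{lem:Y}
Let $|J|\ge\beta n$. Then $Y_J(0)\le\CA+Ce^{-cn}$. In Case 2, let $\sigma$ be admissible with $\|P_\CN x_\sigma\|\le t\sqrt n$, and let $g\in\CH_r\ominus\CN$ have $\|g\|\le2\sqrt n$. If $|\theta|\le1/(t\Gamma)$ and $|\tau|\le\sqrt\Gamma$, then $y_0=G(4\theta x_\sigma+\tau g/\Gamma)$ satisfies
\[
Y_J(y_0)\le\CA e^{-c\kappa^2\|y_0\|^2/\Lambda^2}+Ce^{-cn}.
\]
Moreover, $\|Gx_\sigma\|\ge c/E$.
\end{lemma}
\begin{proof}
We treat the first claim at the same time by taking $\theta=\tau=0$. Let $\gamma$ and $g'$ be independent standard Gaussians on $\CN$ and $\CH_r\ominus\CN$. Then $Y_J(y_0)=|\E e^{\ii\ip{x_\zeta}y}|$, where $y=\gamma/t+Gg'/\Gamma+y_0$. With probability $1-Ce^{-cn}$, both $\gamma$ and $g'$ have norm at most $2\sqrt n$. In that case $\|y\|\le n^C\eps^{-2}\le e^{c_1n}$, and
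\[
\|(M-\mu)y-4\theta x_\sigma\|\le\frac{10\eps\|\gamma\|}t+\frac{\|g'\|+|\tau|\|g\|}\Gamma+4|\theta|\|P_\CN x_\sigma\|\le C\sqrt{n/\Gamma}\le C\kappa\sqrt n.
\]
So \eqref{eq:char} gives $Y_J(y_0)\le C\,\E e^{-\la\|y\|^2}+Ce^{-cn}$, where $\la=c\kappa^2\le1/2$. With $Q=1+2\la G^2/\Gamma^2$, this Gaussian integral equals
\[
(1+2\la/t^2)^{-\dim\CN/2}(\det Q)^{-1/2}e^{-\la\ip{y_0}{Q^{-1}y_0}}.
\]
Since $\det Q\ge\la\Lambda^2$ and $\|Q\|\le\Lambda^2$, the bounds on $Y_J$ follow.

For the last claim, use the graph that witnesses $\CG_r$. At least $\beta n/2$ rows $j\notin Z$ have $\sigma_j\ne0$ and $|d_j|\le C\sqrt n$. Restrict the identity $(M-\mu)Gx_\sigma=x_\sigma-P_\CN x_\sigma$ to these rows. The left side has norm at most $CE\sqrt n\|Gx_\sigma\|$, and the right side has norm at least $c\sqrt n$.
\end{proof}

In Case 1, \eqref{eq:upper} gives $\P(\CC\mid\CF_r)\le CY_I(0)\le C\kappa^{-C}t^{l+1}+Ce^{-cn}$, as required.

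\subsection{The joint small ball estimate}
We are now in Case 2. If $\Gamma=\kappa^{-2}$, let $\psi\equiv1$. Otherwise fix a smooth $\psi\ge0$ that is supported in $[1/2,3]$ and equals $1$ on $[1,2]$. For $g$ standard Gaussian on $\CH_r\ominus\CN$, put
\[
X_g(\theta)=\E_\xi\,\chi(x)\,\psi(\ip g{Gx}/\Gamma)\,e^{\ii\theta\ip x{Gx}}.
\]
On $\CC$, \eqref{eq:upper} and \eqref{eq:quad} give $\chi(x)\E_g\psi(\ip g{Gx}/\Gamma)\ge c$. Majorize the interval in \eqref{eq:quad} by a nonnegative function with Fourier support in $|\theta|\le1/(t\Gamma)$. This gives
\begin{equation}\label{eq:esseen}
\P(\CC\mid\CF_r)\le Ct\Gamma\int_{|\theta|\le1/(t\Gamma)}\E_g|X_g(\theta)|\,d\theta.
\end{equation}
With $\Upsilon=|\theta|\Gamma/\Lambda$, we claim that in this range
\begin{equation}\label{eq:decay}
\E_g|X_g(\theta)|^2\le C\kappa^{-16}\CA^2(1+\Upsilon)^{-4}+Ce^{-cn}.
\end{equation}
Substituting in \eqref{eq:esseen} gives $C\kappa^{-8}t\CA\Lambda+Ce^{-cn}\le C\kappa^{-C}t^{l+1}+Ce^{-cn}$, which proves the theorem.

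To prove \eqref{eq:decay}, write two independent copies of $\xi$ as $\sigma+\zeta$ and $\sigma-\zeta$. The support $J$ of $\zeta$ is a uniformly random subset of $I$. Given $J$, the vectors $\zeta$ and $\sigma$ are independent uniform signs on $J$ and $I\setminus J$. In particular, their joint law is exchangeable. We have
\[
\chi(x_{\sigma+\zeta})\chi(x_{\sigma-\zeta})=\chi(x_\sigma)^2\chi(x_\zeta)^2,\qquad
\ip{x_{\sigma+\zeta}}{Gx_{\sigma+\zeta}}-\ip{x_{\sigma-\zeta}}{Gx_{\sigma-\zeta}}=4\ip{x_\zeta}{Gx_\sigma}.
\]
At a cost of $Ce^{-cn}$, we may assume below that $|J|,|I\setminus J|\ge\beta n$, $\|g\|\le2\sqrt n$ and $\|P_\CN x_\sigma\|\le t\sqrt n$. The last condition is harmless because otherwise $\chi(x_\sigma)^2\le e^{-n/2}$. By Lemma \ref{lem:Y}, $\E\chi(x_\sigma)^2\le\CA+Ce^{-cn}$.

\emph{High frequencies.} For any vector $v$, exchangeability gives
\begin{align*}
\big|\E\chi(x)e^{\ii\theta\ip x{Gx}+\ii\ip xv}\big|^2
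&=\E\chi(x_\sigma)^2e^{2\ii\ip{x_\sigma}v}\chi(x_\zeta)^2e^{4\ii\theta\ip{x_\zeta}{Gx_\sigma}}\\
&\le\E\chi(x_\sigma)^2Y_J(4\theta Gx_\sigma).
\end{align*}
If $\psi\not\equiv1$, expand it as a Fourier integral. In either case, Lemma \ref{lem:Y} and the bound $\|Gx_\sigma\|\ge c\kappa$ yield
\[
|X_g(\theta)|^2\le C\CA^2e^{-c\kappa^4\Upsilon^2/\Gamma^2}+Ce^{-cn}.
\]
This proves \eqref{eq:decay} if $\Gamma=\kappa^{-2}$, if $\Upsilon\le1$, or if $\Upsilon\ge\Gamma^2$.

\emph{Intermediate frequencies.} Suppose that $\Gamma>\kappa^{-2}$ and $1\le\Upsilon\le\Gamma^2$. Write
\[
\psi(s+u)\psi(s-u)=\int F(s,\tau)e^{\ii\tau u}d\tau,\qquad|F(s,\tau)|\le C\1_{s\ge1/2}(1+|\tau|)^{-17}.
\]
The midpoint $\sigma$ thus inherits the lower cutoff:
\[
|X_g(\theta)|^2\le C\,\E_{J,\sigma}\,\chi(x_\sigma)^2\,\1_{\ip g{Gx_\sigma}\ge\Gamma/2}\int\frac{Y_J(G(4\theta x_\sigma+\tau g/\Gamma))}{(1+|\tau|)^{17}}\,d\tau.
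\]
For $|\tau|>\sqrt\Gamma$, use $Y_J\le Y_J(0)$. This range contributes at most $C\CA^2\Gamma^{-8}+Ce^{-cn}$, and $\Gamma^{-8}\le\Upsilon^{-4}$. For the remaining $\tau$, apply Lemma \ref{lem:Y}. It suffices to show, for each $\sigma$, that
\[
\E_g\1_{\ip g{Gx_\sigma}\ge\Gamma/2}\int\exp\Big(-\frac{c\kappa^2\|4\theta Gx_\sigma+\tau Gg/\Gamma\|^2}{\Lambda^2}\Big)\frac{d\tau}{(1+|\tau|)^{17}}\le C\kappa^{-8}\Upsilon^{-4}.
\]
If $\|Gx_\sigma\|\le\Gamma/\sqrt\Upsilon$, the indicator has expectation at most $e^{-\Upsilon/8}$. Otherwise $\|4\theta Gx_\sigma\|\ge4\Lambda\sqrt\Upsilon$. The exponential is then at most $e^{-c\kappa^2\Upsilon}$, unless $|\tau|\|Gg\|/\Gamma\ge2\Lambda\sqrt\Upsilon$. Since $\E\|Gg\|^8\le C(\Lambda\Gamma)^8$, Markov's inequality bounds the contribution of this last event by $C\Upsilon^{-4}$. This proves \eqref{eq:decay}. \qed

\section{Large Coordinates: Proof of Theorem \ref{thm:deloc}}

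Note that $\eta=n^{-o(1)}$. Let $K$ be a large constant depending on $p$; the constant $C_1$ is chosen after $K$. Fix $T$ with $|T|\le3\eta^8n$ and an integer $\mu$ with $|\mu|\le E\sqrt n$. Put
\[
U=[n]\setminus T,\qquad z=\mu+\ii\eta\sqrt n,\qquad R=(H^U-z)^{-1},\qquad \mathfrak m=n^{-1/2}\tr R.
\]
Then $\|R\|_\HS^2=\eta^{-1}\im\mathfrak m$.

\begin{lemma}\label{lem:HS}
We have $\P(\|R\|_\HS^2<K)\le2e^{-\eta^6n}$.
\end{lemma}
\begin{proof}
Changing one edge changes $\mathfrak m$ by at most $2\eta^{-2}n^{-3/2}$. By the bounded differences inequality, it suffices to prove $\im\E\mathfrak m\ge2K\eta$. Suppose that this fails. Then $|\E\mathfrak m|^2\le\E\|R\|_\HS^2\le2K$.

We use the Schur complement comparison of \cite{HL}. Fix $j\in U$, and let $\omega=(\omega_{jl})_{l\in U\setminus\{j\}}$. Let $R^{(j)}$ be the resolvent of the minor of $H^U$ with $j$ removed, and let $R'=(H^{U\setminus\{j\}}-z)^{-1}$. Then
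\[
R_{jj}^{-1}=\ip\omega\1-z-\omega^TR^{(j)}\omega.
\]
The matrix $R'$ is independent of $\omega$, and $\|R^{(j)}-R'\|\le\eta^{-2}/n$. Also $|\tr R-\tr R^{(j)}|\le\pi/(\eta\sqrt n)$, by interlacing. The variances of $\tr R$ and of $\omega^TR'\omega$ given $R'$ are at most $C\eta^{-4}$. Therefore
\[
\E\big|\omega^TR^{(j)}\omega-p(1-p)\sqrt n\,\E\mathfrak m\big|\le C\eta^{-2}.
\]
So this difference is at most $\eta\sqrt n$, except with probability $n^{-1/2+o(1)}$. By the Berry--Esseen theorem,
\[
\P\big(|\ip\omega\1-\mu-p(1-p)\sqrt n\re\E\mathfrak m|\le\eta\sqrt n\big)\ge c\eta e^{-C(E^2+K)}.
\]
On both events together, $|R_{jj}^{-1}|\le CK\eta\sqrt n$. Always $-\im R_{jj}^{-1}\ge\eta\sqrt n$, so on these events $\im R_{jj}\ge c/(K^2\eta\sqrt n)$. Taking expectations and summing over $j$ gives $\im\E\mathfrak m\ge cK^{-2}e^{-C(E^2+K)}$. For large $C_1$ this exceeds $2K\eta$, a contradiction.
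\end{proof}

The matrix $W_{UT}$ is independent of $R$. If $\|R\|_\HS^2\ge K$ and $v\in\R^T$ is a fixed unit vector, then \eqref{eq:HW} gives $\|RW_{UT}v\|\ge c\sqrt K$, except with probability $2e^{-c\eta^2n}$. There are at most $\exp(C\eta^8n\log(1/\eta))$ choices of $T$, $\mu$ and a point $v$ in an $\eta$-net of the unit sphere. On the norm event, $\|RW_{UT}\|\le C_0/\eta$. Hence, for large $K$ and with probability $1-Ce^{-c\eta^6n}$,
\begin{equation}\label{eq:expand}
\|RW_{UT}v\|\ge100\|v\|\qquad\text{for all such $T$, $\mu$ and all }v\in\R^T.
\end{equation}

Now let $y,\mu,T$ be as in the theorem. Round $\mu$ toward zero to an integer, which increases the residual to at most $2\eta\sqrt n$. Enlarge $T$ to contain $Z$ and the $\lceil\eta^8n\rceil$ largest coordinates of $y$ in absolute value. Then $|T|\le3\eta^8n$ and $\|y_U\|_\infty\le(\eta^8n)^{-1/2}$.

Let $\tilde d=W_{UT}\1$ and $T'=\{j\in U:|\tilde d_j|>\eta\sqrt n/2\}$. On the norm event, $|T'|\le C\eta^6n$. By the bound on submatrices, which fails with probability at most $e^{-c\eta^6n}$,
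\[
\|\tilde d\,y_U\|\le\eta\sqrt n/2+\|W_{T'T}\|\sqrt{|T|}\,\|y_U\|_\infty\le\eta\sqrt n.
\]
The rows in $U$ therefore give $\|W_{UT}y_T-(H^U-\mu)y_U\|\le3\eta\sqrt n$. Multiplying by $R$, we get $\|RW_{UT}y_T\|\le4$. By \eqref{eq:expand}, $\|y_T\|\le1/25$. \qed

\section{Eigenvalue Repulsion: Proof of Theorem \ref{thm:main}}

By monotonicity we may assume $e^{-c_1n/4}\le\delta\le1$. Put $\eps=\delta/\sqrt n$. The norm event and Hoeffding's inequality give $\la_2(L_n)\ge pn-\|H\|\ge pn/2$ with probability $1-Ce^{-cn}$. This settles the index $i=1$.

Since $\la_{j+1}(L_n)=pn+\la_j(M_0)$, it remains to bound the probability of the event
\[
\CC_0=\{\la_{i+k}(M_0)-\la_i(M_0)\le\eps\}.
\]
For a large constant $C_2$, put $\sE=\lceil2|h_1|/\sqrt n\rceil+C_2$. This variable is subgaussian, uniformly in $n$, and it is $\CF_r$-measurable for every $r\ge1$. Let $\CC_r^*$ be the event that $\la_i(M_r),\dots,\la_{i+k-r}(M_r)$ lie in $[-\sE\sqrt n,\sE\sqrt n]$ and within $\eps$ of each other. By interlacing, $\CC_{r-1}^*\subset\CC_r^*\in\CF_r$. The events $\{\sE>c_1\sqrt n\}$ and $\CG_r^c$ have exponentially small probability. We absorb them, along with any polynomial factors, into $Ce^{-cn}$.

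\subsection{Choosing the first pair}
Assume $\CC_0$ and the norm event. Choose orthonormal eigenvectors for the cluster, let $P$ project onto their span, and let $u$ be one of them, with eigenvalue $\la$. Put $q_{aa'}=\|P(e_a-e_{a'})\|^2/2$, so that $q_{aa'}\ge(u_a-u_{a'})^2/2$.

Let $T$ be any set with $|T|\le n/100$ and $\|u_T\|\le1/10$. Define
\[
A_1=\{a\notin T:|d_a-\la|\le10C_0\sqrt n\},\qquad A_2=\{a'\notin T:|d_{a'}|\le10C_0\sqrt n\}.
\]
Since $\|(d-\la)u\|=\|Wu\|\le C_0\sqrt n$, we have $\|u_{A_1^c}\|^2\le1/50$. Also $|A_2^c|\le n/50$. As $u\perp\1$,
\[
\sum_{a\in A_1,\,a'\in A_2}(u_a-u_{a'})^2\ge|A_2|\,\|u_{A_1}\|^2-2\Big|\sum_{A_1^c}u_a\Big|\Big|\sum_{A_2^c}u_{a'}\Big|\ge0.9n.
\]
Call $(a,a')\in A_1\times A_2$ \emph{selected} if $q_{aa'}\ge1/(5n)$. Then
\begin{equation}\label{eq:mass}
\sum_{\text{selected}}q_{aa'}\ge n/4.
\end{equation}
Relabel a selected pair as $(1,2)$. Then $|\la|\le2|h_1|+20C_0\sqrt n+2$. Hence $\CC_0^*$ holds, and $E_0:=\lceil|\la|/\sqrt n\rceil+1\le\sE$.

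We now take expectations in \eqref{eq:mass} and use the symmetry of the vertices. Split according to the dyadic $\Gamma\le C\sqrt n$ with $1/\Gamma\le\|Pw_1\|\le2/\Gamma$. By Theorem \ref{thm:cond} with $r=1$ and $l=k$, the contribution of one value of $\Gamma$ to $\P(\CC_0)$, given $\CF_1$, is at most
\begin{equation}\label{eq:scale}
C\sE^C\,n\Gamma^{-2}(\eps\Gamma)^{k+1}\,\1_{\CC_1^*}+Ce^{-cn}.
\end{equation}

\subsection{The case $k=1$}
Here \eqref{eq:scale} is at most $C\sE^C\delta^2+Ce^{-cn}$ for every $\Gamma$, so we must count the scales that occur. Let $\CB$ be the event that some $y\in\CH_1$ violates Theorem \ref{thm:deloc} for some integer $E\le(\log n)^{1/4}$. Then $\CB\in\CF_1$ and $\P(\CB)\le e^{-\sqrt n}\log n$.

We claim that $T$ can be chosen so that every selected pair, after relabeling, satisfies $\CB$ or
\begin{equation}\label{eq:range}
\min(nq,1/q)\le e^{C\sE^4},\qquad q=q_{aa'}.
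\end{equation}
If $E_0>(\log n)^{1/4}$, take $T=\emptyset$; then \eqref{eq:range} is automatic. Otherwise put $\eta=e^{-C_1E_0^2}$, and consider two possibilities.
\begin{itemize}
\item Every set $T'$ with $|T'|\le\eta^8n$ has $\|u_{T'}\|\le1/10$. Take $T=\{j:P_{jj}>2\eta^{-8}/n\}$, which has at most $\eta^8n$ elements. For a selected pair, $q\le P_{aa}+P_{a'a'}\le4\eta^{-8}/n$, so \eqref{eq:range} holds.
\item Some set $T'$ with $|T'|\le\eta^8n$ has $\|u_{T'}\|>1/10$. Take $T=\emptyset$. If $q\ge\eta^2$, then \eqref{eq:range} holds. If $q<\eta^2$, put $y=u-\ip u{w_1}w_1\in\CH_1$. Then $\|(H-\la)y\|_*\le\sqrt{qn}\le\eta\sqrt n$ and $\|y_{T'}\|>1/20$, so $\CB$ holds.
\end{itemize}
This proves the claim.

Condition \eqref{eq:range} allows $O(\sE^4)$ dyadic scales, determined by $\CF_1$. On $\CB$ we use all $O(\log n)$ scales. Summing \eqref{eq:scale} and applying the Cauchy--Schwarz inequality,
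\[
\P(\CC_0)\le C\delta^2\,\E\big[\sE^C(1+\1_\CB\log n)\big]+Ce^{-cn}\le C\delta^2+Ce^{-cn}.
\]

\subsection{The case $k\ge2$}
Take $T=\emptyset$. The sum of \eqref{eq:scale} over $\Gamma$ is now geometric, and gives
\begin{equation}\label{eq:step1}
\P(\CC_0)\le C\delta^{k+1}\,\E[\sE^C\1_{\CC_1^*}]+Ce^{-cn}.
\end{equation}

Fix $2\le r\le k$ and an integer $1\le E\le c_1\sqrt n$. Assume $\CC_{r-1}^*\cap\{\sE=E\}\cap\CG_{r-1}$, and let $u$ be a unit eigenvector of $M_{r-1}$ in the cluster. Theorem \ref{thm:struct} with $\theta=0$ gives $\|u_J-\phi\1\|\ge\kappa$ for all $\phi$ and all $|J|\ge\beta n$. Hence, for each $a$, fewer than $\beta n$ indices $a'$ satisfy $|u_a-u_{a'}|<\kappa/\sqrt n$. So at least half of the pairs outside $[2r-2]$ have $q_{aa'}\ge\kappa^2/(2n)$, where $q_{aa'}$ now refers to the cluster of $M_{r-1}$.

The event $\CC_{r-1}^*\cap\{\sE=E\}$ is invariant under permutations of the vertices outside $[2r-2]$. Average over these pairs, apply Theorem \ref{thm:cond} with $l=k-r+1$, and sum over dyadic $\Gamma\le C\sqrt n/\kappa$. We obtain
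\[
\P(\CC_{r-1}^*,\ \sE=E)\le CE^C\delta^{k-r+2}\,\P(\CC_r^*,\ \sE=E)+Ce^{-cn}.
\]
Use this for $r=2,\dots,k$ in \eqref{eq:step1}, and sum over $E$. Since $\E\,\sE^C$ is bounded,
\[
\P(\CC_0)\le C\delta^{(k+1)+k+\dots+2}+Ce^{-cn}=C\delta^{k(k+3)/2}+Ce^{-cn}.
\]
This completes the proof. \qed

\end{document}
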